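\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\pH}{p_{\cH}}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Free}{\mathrm{Free}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Supersaturation at the sharp Ramsey threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Friedgut, Kuperwasser, Samotij, and Schacht proved that being Ramsey for $H$ in $r$ colours has a sharp threshold in $G_{n,p}$, for a class of graphs $H$ that contains all cliques and cycles. We show, for the same graphs, that the threshold is also the point at which the property becomes robust. At $1+\eps$ times the threshold, with probability at least $1-\exp(-\eps^Cn^2p)$, every $r$-colouring has $\eps^Cn^2p$ edge-disjoint monochromatic copies of $H$. Here $\eps$ may be as small as a negative power of $n$. This follows from a general theorem on colouring random induced subhypergraphs, which needs no symmetry and also applies to Schur's theorem in $\{1,\dots,n\}$.
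\end{abstract}

\maketitle

\section{Introduction}

We write $G\to(H)_r$ if no $r$-colouring of the edges of $G$ avoids monochromatic copies of $H$. R\"odl and Ruci\'nski~\cite{RR} proved that, when $H$ contains a cycle, the threshold for $G_{n,p}\to(H)_r$ has order $n^{-1/m_2(H)}$, where $m_2(H)$ is the maximum of $(e_J-1)/(v_J-2)$ over all $J\subseteq H$ with $v_J\ge3$. They proved more when $p$ exceeds this function by a \emph{large} constant factor. In that range the failure probability is exponentially small in $n^2p$, and every colouring makes a positive proportion of the copies of $H$ monochromatic.

The threshold was shown to be sharp for triangles and $r=2$ by Friedgut, R\"odl, Ruci\'nski, and Tetali~\cite{FRRT}. Schacht and Schulenburg~\cite{SS} extended this to strictly $2$-balanced, nearly bipartite graphs. Friedgut, Kuperwasser, Samotij, and Schacht~\cite{FKSS}, whose paper is the closest to ours, treated a much larger class of graphs and all $r$. These proofs rely on Friedgut's criterion~\cite{Fri}. Just above the threshold they yield a single monochromatic copy, with probability $1-o(1)$.

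Recently, Lee, Lee, and Seo~\cite{LLS} showed that, for each small fixed $t>0$, the property that every colouring makes more than a $t$-proportion of the copies of $H$ monochromatic has a sharp threshold of its own. These results do not by themselves relate the two kinds of threshold. There might be a whole interval of constants $c$ for which $G_{n,cn^{-1/m_2(H)}}$ is Ramsey, but stops being so once a vanishing proportion of its edges is deleted. We show that there is no such interval.

\subsection{Graph properties}
A graph $H$ is \emph{strictly $2$-balanced} if the maximum defining $m_2(H)$ is attained only by $H$. Following~\cite{FKSS}, $H$ is \emph{collapsible} if, whenever $a$ is an endpoint of an edge $e$, some $H\setminus f$ has a homomorphism to $H\setminus e$ that sends both ends of the edge $f$ to $a$. Cliques and odd cycles are collapsible.

\begin{thm}\label{thm:graphs}
Let $r\ge2$ and let $H$ be a strictly $2$-balanced graph with a cycle that is bipartite or collapsible. Define $\hat p=\hat p(n)$ by $\Pr(G_{n,\hat p}\to(H)_r)=1/2$. There are $c,C>0$ such that the following hold for all large $n$ and all $\eps\in[n^{-c},1/2]$.
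\begin{enumerate}[label=(\roman*)]
\item If $p\le(1-\eps)\hat p$, then $\Pr(G_{n,p}\to(H)_r)\le n^{-c}$.
\item If $p\ge(1+\eps)\hat p$, then, with probability at least $1-\exp(-\eps^Cn^2\hat p)$, every $r$-colouring of $G_{n,p}$ has at least $\eps^Cn^2\hat p$ edge-disjoint monochromatic copies of $H$.
\end{enumerate}
\end{thm}

For fixed $\eps$, both bounds in (ii) have the best possible order. Indeed, when $p=O(\hat p)$, the graph $G_{n,p}$ is empty with probability $\exp(-O(n^2\hat p))$ and typically has $O(n^2\hat p)$ edges. The theorem also places the threshold of~\cite{LLS} for the proportion $t$ between $(1-o(1))\hat p$ and $(1+O(t^{1/C}))\hat p$.

\subsection{Arithmetic properties}
A \emph{Schur triple} consists of three distinct integers, one of which is the sum of the other two. Graham, R\"odl, and Ruci\'nski~\cite{GRR} studied colourings of the binomial random subset $[n]_p$ of $[n]=\{1,\dots,n\}$ that avoid monochromatic Schur triples; the threshold has order $n^{-1/2}$. In~\cite{FKSS}, sharpness is proved in cyclic groups of prime order, because that argument requires symmetry. Ours does not.

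\begin{thm}\label{thm:Schur}
Let $r\ge2$ and let $\hat p$ be the density at which $[n]_p$ has an $r$-colouring without monochromatic Schur triples with probability $1/2$. There are $c,C>0$ such that the following hold for all large $n$ and all $\eps\in[n^{-c},1/2]$. If $p\le(1-\eps)\hat p$, then such a colouring exists with probability at least $1-n^{-c}$. If $p\ge(1+\eps)\hat p$, then, with probability at least $1-\exp(-\eps^C\sqrt n)$, every $r$-colouring of $[n]_p$ has at least $\eps^C\sqrt n$ disjoint monochromatic Schur triples.
\end{thm}

\begin{remark}
Our results fall short of the full picture. We do not prove that $\hat p\cdot n^{1/m_2(H)}$ converges (see~\cite{FKSS} and~\cite[Problem~2.4]{Con}), we do not treat graphs such as the Petersen graph, and our exponents $c$ and $C$ are not optimised. Van der Waerden's theorem is not covered, since we need a polynomial supersaturation estimate.
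\end{remark}

\subsection{Organisation}
Section~\ref{sec:main} states the general theorem and Section~\ref{sec:outline} sketches its proof. Sections~\ref{sec:tools} and~\ref{sec:local} collect tools and describe the local structure of the random hypergraph. The proof occupies Sections~\ref{sec:branches}--\ref{sec:proof}, and Section~\ref{sec:applications} deduces Theorems~\ref{thm:graphs} and~\ref{thm:Schur}.

\section{The main result}\label{sec:main}

Fix $s\ge3$ and $r\ge2$. Let $\cH$ be a sequence of $s$-uniform hypergraphs with vertex sets $V$, where $|V|\to\infty$, and put
\[
d:=e(\cH)/|V|,\qquad \pH:=d^{-1/(s-1)},\qquad N:=\pH|V|.
\]
Let $\Delta_t$ be the largest number of edges that contain a given $t$-set, and let $V_p$ be the binomial random subset of $V$. A colouring is \emph{proper} if it has no monochromatic edge. A set $W\subseteq V$ is \emph{colourable} if $\cH[W]$ has a proper $r$-colouring.

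We use two notions from~\cite{FKSS}. A \emph{star} consists of a vertex, its \emph{centre}, and $r-1$ edges that contain the centre and are otherwise disjoint. A \emph{constellation} consists of $s$ vertex-disjoint stars whose centres form an edge. Given a partial colouring, a star is \emph{$i$-rainbow} if its edges, with the centre removed, are monochromatic in the $r-1$ colours other than $i$. A constellation is \emph{rainbow} if its stars are $i$-rainbow for a common $i$.

A \emph{walk} is a sequence $u_0,A_1,u_1,\dots,A_j,u_j$, where $j\ge0$ and $u_{i-1},u_i$ are distinct vertices of the edge $A_i$. A \emph{steering rule} takes a walk and an edge $A$ containing its last vertex, and selects another vertex of $A$. A walk is \emph{steered} if every $u_i$ with $i\ge1$ was selected in this way. Our assumptions are as follows.

\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} \emph{Strong non-clusteredness.} For some $\gamma\in(0,1]$, we have $\Delta_1=O(d)$ and $\Delta_t=O(|V|^{-\gamma}\pH^{t-1}d)$ for $2\le t\le s-1$. Moreover, for any distinct $u,u'$, there are $O(|V|^{-\gamma}d)$ sets $T$ such that both $T\cup\{u\}$ and $T\cup\{u'\}$ are edges.
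\item\label{B2} \emph{Mixing.} There are a steering rule and an integer $k\ge1$ such that every steered walk has $O(d^k/|V|)$ steered extensions by $k$ edges that end at any given vertex.
\item\label{B3} \emph{Colourability of typical bounded sets.} For every fixed $h$, there is a family $\mathcal F$ of sets with $\sum_{F\in\mathcal F}\pH^{|F|}\le|V|^{-\Omega(1)}$ such that each non-colourable set with at most $h$ vertices contains a member of $\mathcal F$.
\item\label{B4} \emph{The polynomial star-constellation property.} There is an integer $a\ge1$ such that, whenever $|V|^{-1/a}\le\varphi\le1/a$, every partial colouring with at least $\varphi d^{r-1}|V|$ rainbow stars has at least $\varphi^ad^{(r-1)s+1}|V|$ rainbow constellations.
\end{enumerate}

In comparison with the general theorem of~\cite{FKSS}, symmetry is replaced by mixing and choosability by colourability, while the other conditions are required in polynomial form.

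\begin{thm}\label{thm:main}
Suppose that $\cH$ satisfies \ref{B1}--\ref{B4} and let $C_0\ge1$. There are $c,C>0$ such that, for all large $|V|$, all $p\in[\pH/C_0,C_0\pH]$, and all $\eps\in[|V|^{-c},1/2]$,
\[
\Pr(V_{(1+\eps)p}\text{ is colourable})\ge\exp(-\eps^CN)
\quad\Longrightarrow\quad
\Pr(V_p\text{ is colourable})\ge1-|V|^{-c}.
\]
\end{thm}

\begin{cor}\label{cor:main}
Suppose further that the density $\hat p$ at which $V_p$ is colourable with probability $1/2$ satisfies $\hat p=\Theta(\pH)$. There are $c,C>0$ such that, for all large $|V|$ and all $\eps\in[|V|^{-c},1/2]$, the set $V_{(1-\eps)\hat p}$ is colourable with probability at least $1-|V|^{-c}$ and, with probability at least $1-\exp(-\eps^CN)$, every $r$-colouring of $V_{(1+\eps)\hat p}$ has at least $\eps^CN$ disjoint monochromatic edges.
\end{cor}

\begin{proof}
We shall see in Section~\ref{sec:tools} that $N=\Omega(|V|^\gamma)$. So the first assertion follows from Theorem~\ref{thm:main}, with $p=(1-\eps)\hat p$, once $c$ is small.

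For the second, let $\rho$ be the probability that $V_{(1+\eps)\hat p}$ can be made colourable by deleting at most $s\eps^CN$ vertices. This event contains the one we wish to exclude. Delete each vertex independently with probability $\eps/4$. The resulting random set has density at least $(1+\eps/2)\hat p$ and is colourable with probability at least $\rho(\eps/4)^{s\eps^CN}$. By Theorem~\ref{thm:main} with $p=\hat p$, this is at most $\exp(-(\eps/2)^{C'}N)$ for some constant $C'$. Hence $\rho\le\exp(-\eps^CN)$ if $C$ is large enough.
\end{proof}

\section{An outline of the proof}\label{sec:outline}

Let $Z=V_p$ and let $Y$ be an independent, sparser random set. We study the logarithm $\Phi(Z)$ of the conditional probability that $Z\cup Y$ is colourable, truncated from below. The hypothesis of Theorem~\ref{thm:main} says that $\Phi$ is close to its maximum with a probability that is not too small. We want the same to hold with probability close to one. The entropy method reduces this to showing that deleting one vertex $v$ rarely increases $\Phi$ by much. Bounding the effect of one coordinate is also the basis of the recent concentration results for random $k$-SAT and hypergraph colouring~\cite{Car,OAI,Zak}. There the constraints are independent, whereas here they are determined by $Z$.

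To compare $Z$ with $Z\setminus\{v\}$, we remove a neighbourhood of $v$ and recolour it by hand. This neighbourhood ends in small trees, which we call branches. Each branch places a demand on the colouring of the rest of $Z$.

The first step (Section~\ref{sec:branches}) shows that, wherever a branch is rooted, its demand is rarely expensive. Otherwise the colourings that extend to $Y$ would share a frozen part of low entropy with many rainbow stars, and by \ref{B4} such a part does not extend to $Y$.

The failure probability obtained in this way is far too large. The second step (Section~\ref{sec:vertex}) raises it to an arbitrarily high power. We show that almost always there is a bounded set of branches such that, if we leave these in place, the demands of all the others are cheap. A bounded set of branches far from $v$ cannot prevent us from colouring $v$.

The resulting inequality turns a lower bound $e^{-\lambda N}$ on the probability of being colourable into $e^{-\lambda^2N}$, at a slightly smaller density. Section~\ref{sec:proof} iterates this.

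\section{Preliminaries and tools}\label{sec:tools}

Until the end of Section~\ref{sec:proof}, we assume \ref{B1}--\ref{B4}, that $|V|$ is large, and that $\pH/C_0\le p\le2C_0\pH$. Implicit constants are uniform in $p$ and in the parameter $\theta$ of Section~\ref{sec:branches}. As $\Delta_{s-1}\ge1$ and $\Delta_2=\Omega(d/|V|)$, assumption \ref{B1} gives $p=O(|V|^{-\gamma})$ and $N=\Omega(|V|^\gamma)$. It also gives
\begin{equation}\label{eq:deg}
\Delta_tp^{s-t}=\begin{cases}O(1)&\text{if }t\in\{1,s\},\\O(|V|^{-\gamma})&\text{if }2\le t\le s-1.\end{cases}
\end{equation}
We fix a constant $D\ge\max\{1,\Delta_1p^{s-1}\}$.

\subsection{Concentration}
We use the inequalities of Harris and Janson~\cite{Jan}, and the following form of the modified logarithmic Sobolev inequality~\cite[Theorem~6.6]{BLM}. Let $\Phi$ be a decreasing function on the subsets of $V$ and let $Z=V_p$. Put $D_v:=\Phi(Z\setminus\{v\})-\Phi(Z)$ and $\psi(t):=t^{-1}\log\Ex e^{t\Phi(Z)}$. Then, for all $t>0$,
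\begin{equation}\label{eq:lsi}
t^2\psi'(t)\cdot\Ex e^{t\Phi(Z)}\le\sum_{v\in V}\Ex\big[e^{t\Phi(Z\setminus\{v\})}\min\{t^2D_v^2,1\}\big].
\end{equation}
The cited theorem has $1-(1+tD_v)e^{-tD_v}$, which is smaller, in place of the minimum.

The next lemma is the usual moment bound for upper tails, see~\cite{JOR}.

\begin{lemma}\label{lem:tail}
Let $X=\sum_iw_i\mathbf 1[B_i\subseteq V_p]$, where $w_i\ge0$ and $|B_i|\le m=O(1)$. Let $\mu'$ be the maximum of $\sum_{i:B_i\supseteq T}w_ip^{|B_i\setminus T|}$ over all nonempty sets $T$. With probability $1-|V|^{-\omega(1)}$, we have $X\le2\Ex X+\mu'(\log|V|)^{O(1)}$.
\end{lemma}

\begin{proof}
Let $h=\lceil\log^2|V|\rceil$. Conditioning on the presence of at most $mh$ given vertices increases the mean of $X$ by at most $(mh)^m\mu'$. Expanding $X^h$ one factor at a time, we get $\Ex X^h\le(\Ex X+(mh)^m\mu')^h$. Now apply Markov's inequality.
\end{proof}

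\subsection{Decorrelation}
The following is a version of the pinning lemma~\cite{CKPZ,RT} for sparse families of sets. It takes the place of the container lemma. We write $\mathrm H$ and $\mathrm I$ for entropy and mutual information.

\begin{lemma}\label{lem:pin}
Let $\sigma$ be a random $r$-colouring of a set $Z$ with $O(N)$ elements. Let $\mu$ be a measure on the subsets of $Z$ with at most $m=O(1)$ elements. Suppose that the sets containing any given element have measure $O(1/N)$, and those containing any two given elements have measure at most $\eta/N$. If $\tau,\delta\in(0,1)$ satisfy $(\tau\delta^2/2)^m\delta\ge m\eta$, then some $Q\subseteq Z$ with $|Q|=O(\tau N)$ satisfies
\[
\int\Big(\sum_{z\in S}\mathrm H(\sigma_z\mid\sigma_Q)-\mathrm H(\sigma_S\mid\sigma_Q)\Big)\,d\mu(S)=O(\delta).
\]
\end{lemma}

\begin{proof}
By the chain rule, the integrand is at most $\sum_{z\in S}\mathrm I(\sigma_z;\sigma_{S\setminus\{z\}}\mid\sigma_Q)$. Let $J=\lceil\delta^{-2}\rceil$, and let $Q_j$ be the union of the first $j$ of $J$ independent copies of $Z_{\tau/J}$.

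Fix $z$. Call $j<J$ \emph{rich} if the sets $S\ni z$ with $\mathrm I(\sigma_z;\sigma_{S\setminus\{z\}}\mid\sigma_{Q_j})\ge\delta$ have measure at least $\delta/N$. In that case we may greedily choose at least $\delta/(m\eta)$ such sets that are disjoint apart from $z$. Given $Q_j$, with probability at least $1-1/e$ the set $Q_{j+1}$ contains one of them, except possibly for $z$. When this happens, $\mathrm H(\sigma_z\mid\sigma_{Q_{j+1}})\le\mathrm H(\sigma_z\mid\sigma_{Q_j})-\delta$. These entropies decrease from at most $\log r$, so the expected number of rich indices is $O(1/\delta)$.

Thus a uniformly random $j<J$ is rich with probability $O(\delta)$, and the expected contribution of $z$ to the integral for $Q=Q_j$ is $O(\delta/N)$. Sum over $z$. Since $\Ex|Q_j|\le\tau|Z|$, Markov's inequality supplies the set $Q$.
\end{proof}

\section{Local structure}\label{sec:local}

\subsection{Loops}
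We often grow a set $X\subseteq V$ by adding one edge $A$ at a time. Such a step is \emph{clean} if $A$ has exactly one vertex in the current set. We then call this vertex the \emph{parent}, the other vertices of $A$ its \emph{children}, and $A$ a \emph{child edge} of the parent. A step is \emph{degenerate} if $A$ has between $2$ and $s-1$ vertices in the current set. It is also called degenerate if it is clean, with parent $u$, and $(A\setminus\{u\})\cup\{u'\}$ is an edge for another vertex $u'$ of the current set. A \emph{loop} at $X$ is a sequence of clean steps, possibly empty, followed by a degenerate step.

By~\eqref{eq:deg} and the last part of \ref{B1}, if $M$ is a constant and $|X|\le\log^3|V|$, then
\begin{equation}\label{eq:loops}
\sum(Mp)^{\#\text{new vertices}}\le|V|^{-\gamma+o(1)},
\end{equation}
where the sum is over all loops at $X$ with at most $(\log\log|V|)^2$ steps. Indeed, each step contributes a polylogarithmic factor, and the last one a further $|V|^{-\gamma}$.

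\begin{lemma}\label{lem:forest}
Suppose that $X\subseteq W$ and that $\cH[W]$ contains no loop at $X$ with at most $s\ell+1$ steps. List the edges of $\cH[W]$ that are not inside $X$ and have a vertex at distance less than $\ell$ from $X$, in order of their distance from $X$. Then each of them is a clean step, so that they form a forest rooted in $X$.
\end{lemma}

\begin{proof}
Let $A$ be the first edge that is not clean. Add to $X$ the paths that lead to the vertices of $A$ in the forest built so far. This takes at most $s\ell$ clean steps. If $A$ still has a new vertex, then it completes a loop. Otherwise, let $A^*$ be the step at which $A$ becomes covered, let $u$ be its parent, and let $X'$ be the set just before this step. If $|A\cap X'|\ge2$, then $A$ is degenerate for $X'$. If not, then $A=(A^*\setminus\{u\})\cup\{u'\}$ for some $u'\in X'\setminus\{u\}$, and so $A^*$ is degenerate. Either way we have a loop.
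\end{proof}

The following lemma uses the kind of exploration familiar from proofs of $0$-statements, such as the one in~\cite{NS}.

\begin{lemma}\label{lem:core}
For every $b\ge1$, there is a constant $b_1$ such that $Z=V_p$ has the following property with probability at least $1-|V|^{-3}$. If $X\subseteq W\subseteq Z$, where $|X|\le b$ and $|W|\le\log^3|V|$, every component of $\cH[W]$ meets $X$, and every vertex of $W\setminus X$ lies in at least two edges of $\cH[W]$, then $|W|\le b_1$.
\end{lemma}

\begin{proof}
Let $\ell=\lceil\log_2|W|\rceil+1$. Whenever $X\subseteq X'\subsetneq W$, the hypergraph $\cH[W]$ contains a loop at $X'$ with at most $s\ell+1$ steps. Otherwise the forest of Lemma~\ref{lem:forest} would be nonempty and each of its vertices of depth $1,\dots,\ell-1$ would have at least two children, which gives $2^\ell>|W|$ vertices. So $W$ can be grown from $X$ by adding such loops.

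Let $h=\lceil(b+4)/\gamma\rceil$. By~\eqref{eq:loops}, the probability that $Z$ contains a set of at most $b$ vertices together with $h$ successive such loops is at most $|V|^{b-h\gamma+o(1)}\le|V|^{-3}$. If there is none, then $|W|\le b+hs(s\ell+1)$, and this bounds $|W|$ by a constant.
\end{proof}

\subsection{Branches}
Put $k_1:=k\lceil2/\gamma+2\rceil$ and $L:=k_1+3$. Let $K$ be a constant, to be fixed in~\eqref{eq:K}. A \emph{tree} rooted at $y$ is a set of edges that can be added to $\{y\}$ by clean steps.

\begin{dfn}
A \emph{branch} at $y$ over a set $Z$ is a tree rooted at $y$ whose vertices are divided into \emph{inner} and \emph{outer} ones as follows. The root is inner and every inner vertex has at most $K$ child edges. Outer vertices lie in $Z$ and have no child edges. Moreover:
\begin{itemize}
\item A child edge of an inner vertex of depth less than $k_1$ has exactly one inner child, which is the one selected by the steering rule for the walk from $y$. The inner vertices of depth $k_1$ are called \emph{hubs}.
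\item All children of a hub are inner. They are called \emph{tips}.
\item The child edges of a tip $w$ are all the edges $A\ni w$ with $A\setminus\{w\}\subseteq Z$. Their other vertices are outer and are called \emph{terminals}.
\end{itemize}
The \emph{weight} of a branch is $p^j$, where $j$ is the number of its inner vertices other than $y$.
\end{dfn}

A \emph{stem} from $y$ to $u$ is a tree shaped like the part of a branch that leads from the root $y$ to a hub $u$. That is, it is a steered path with $k_1$ edges. A \emph{fork} from $y$ to distinct vertices $z,z'$ is a tree shaped like the union of the paths from the root to two terminals $z,z'$. Inner and outer vertices, and weights, are defined as for branches. We say that a stem or a fork is \emph{over $Z$} if its outer vertices, other than $z$ and $z'$, lie in $Z$.

We call $Z\subseteq V$ \emph{typical} if the following hold, with suitable implicit constants that do not depend on $K$.
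\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} We have $|Z|=O(N)$, and $\cH[Z]$ has maximum degree $(\log|V|)^{O(1)}$. For all $u\in V$ and $1\le j\le s-1$, there are $O(p^{-j})$ edges that contain $u$ and have at most $j$ other vertices outside $Z$.
\item\label{T2} For all $y,u,z,z'$, the stems over $Z$ from $y$ to $u$ have total weight $O(1/|V|)$, and the forks over $Z$ from $y$ to $z,z'$ have total weight at most $|V|^{-\gamma/2}/N$.
\end{enumerate}
Subsets of typical sets are typical.

\begin{lemma}\label{lem:typical}
The set $V_p$ is typical with probability $1-|V|^{-\omega(1)}$.
\end{lemma}

\begin{proof}
Property \ref{T1} follows from Lemma~\ref{lem:tail} and~\eqref{eq:deg}. For the last part, we count pairs of an edge through $u$ and $j$ further vertices in it, with the rest of the edge in $V_p$. The mean is $O(p^{-j})$ and $\mu'=O(|V|^{-\gamma}p^{-j})$.

For \ref{T2}, fix one of the boundedly many shapes of a stem or a fork. Prescribe the images of a set $P$ of its non-root vertices, consisting of the hub (for a stem) or the two marked terminals (for a fork) and any further outer vertices. Let $\Sigma$ be the number of steered embeddings with root $y$, multiplied by a factor $p$ for each non-root vertex outside $P$. By Lemma~\ref{lem:tail}, it suffices to show that $\Sigma=O(1/N)$ if $|P|=1$ and $\Sigma=O(|V|^{-\gamma}/N)$ if $|P|\ge2$.

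We embed one edge at a time. An edge with $t$ known vertices contributes a factor $O(\Delta_tp^{s-t})$, which is bounded in~\eqref{eq:deg}. Let $A_0$ be the last edge of the stem, or an edge of the fork that contains terminals and, among such edges, has the most vertices in $P$. Thus $1\le|A_0\cap P|\le s-1$. Consider the first $k_1-1$ edges of the path from the root to $A_0$. Each of them has at most $s-2$ vertices in $P$.

If at least $2/\gamma$ of these edges meet $P$, then embedding outwards from the root gives $\Sigma=O(|V|^{-2})$, which suffices. Otherwise, some $k$ consecutive ones avoid $P$. Embed the part of the path that precedes these $k$ edges, starting at the root. Next embed the part that follows them, starting with $A_0$ and moving backwards. Then embed the $k$ edges, and finally the rest of the tree. Both ends of the $k$ edges are known when we reach them, so by \ref{B2} they contribute
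\[
O(d^k/|V|)\cdot p^{k(s-1)-1}=O(1/N).
\]
Every other edge contributes $O(1)$. Finally, suppose that $|P|\ge2$. If $|A_0\cap P|\ge2$, then $A_0$ contributes $O(|V|^{-\gamma})$. If not, some other edge meets $P$. By the choice of $A_0$, it has between $2$ and $s-1$ known vertices when it is embedded, so it contributes $O(|V|^{-\gamma})$.
\end{proof}

\begin{lemma}\label{lem:weights}
There is a constant $M_0\ge1$, independent of $K$, such that for all typical $Z$ and all $y\in V$ the branches at $y$ over $Z$ have total weight at most $M_0$. Moreover:
\begin{enumerate}[label=(\alph*)]
\item those with a given tip have weight $O(1/|V|)$;
\item those in which a given star consists of child edges of a hub have weight $O(d^{1-r}/|V|)$;
\item those with a given terminal have weight $O(1/N)$;
\item those with two given terminals have weight $O(|V|^{-\gamma/2}/N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
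The child edges of a tip are determined by $Z$. The possible sets of child edges of a hub have total weight at most $e^{D}$. Suppose that the possible subtrees below any inner vertex of depth $j+1\le k_1$ have total weight at most $M$. By \ref{T1}, an inner vertex of depth $j$ has $O(1/p)$ possible child edges, so the subtrees below it have total weight $e^{O(M)}$. This gives $M_0$.

It also shows that the branches containing a given subtree of bounded size have at most a constant times the weight of that subtree. So (b) and (d) follow from \ref{T2}. For (a), sum the bound for stems over the $O(d)$ edges through the given tip, each of which has weight $p^{s-1}$. For (c), note that by \ref{T1} a vertex can be a terminal below only $O(1/p)$ tips.
\end{proof}

Put $M_1:=2\exp(DM_0^{s-1})$ and $D_1:=D(2M_1)^{s-1}$, and fix $K$ so large that
\begin{equation}\label{eq:K}
L(sD_1)^LD_1^K/K!\le1/4.
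\end{equation}
From now on, $m$ is a constant upper bound on the number of vertices in a branch.

\section{Branches are rarely harmful}\label{sec:branches}

A constellation, together with the edge formed by its centres, is a tree with $e_0:=(r-1)s+1$ edges and $m_0:=e_0(s-1)+1$ vertices. Let $\alpha:=a+m_0+1$. Let $c_1>0$ be a sufficiently small constant, depending only on the constants chosen so far, and take any $\theta\in[|V|^{-c_1},c_1]$. In particular, we may assume that $\theta^{4\alpha+6}N\to\infty$. Put
\[
\Lambda:=\theta^\alpha,\qquad q:=\theta\pH,\qquad Y:=V_q .
\]
For a set $\cC$ of $r$-colourings of some $W\subseteq V$, let $g(\cC)$ be the probability that some member of $\cC$ extends to a proper colouring of $W\cup Y$. Define
\[
\Phi(\cC):=\max\{\log g(\cC),-\Lambda N\}.
\]
When $\cC$ consists of all colourings of $W$, we write $g(W)$ and $\Phi(W)$. These are decreasing functions of $W$.

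Let $F$ be a partial colouring. A vertex $u\in V$ is \emph{blocked} in colour $i$ if $F$ gives colour $i$ to all of $A\setminus\{u\}$, for some edge $A\ni u$. It is \emph{stuck} if it is blocked in all colours, and \emph{forced} to $i$ if $i$ is the only colour in which it is not blocked. Giving every forced vertex the colour to which it is forced defines another partial colouring $F^*$. A branch is \emph{dead} for $F$ if it has a stuck tip, or if some child edges of one of its hubs form a rainbow star in $F^*$.

\begin{lemma}\label{lem:kill}
Let $Z$ be typical and let $F$ be a partial colouring of $Z$. Suppose that, for some $y$, the branches at $y$ over $Z$ that are dead for $F$ have weight at least $\theta/4$. Obtain $F_1$ from $F$ by uncolouring at most $2\Lambda|Z|$ vertices. Then $g(\{F_1\})\le\exp(-\Omega(\theta^{\alpha-1}N))$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:weights}(a,b), either $\Omega(\theta|V|)$ vertices are stuck or $F^*$ has $\Omega(\theta d^{r-1}|V|)$ rainbow stars. By \ref{T1}, uncolouring one vertex changes the set of blocked colours at only $O(1/p)$ vertices. So passing to $F_1$ affects $O(\Lambda|V|)$ vertices, which lie in $O(\Lambda d^{r-1}|V|)$ stars. Hence the same alternative holds for $F_1$.

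In the first case, $F_1$ can extend only if $Y$ contains no stuck vertex. This has probability $\exp(-\Omega(\theta^2N))$.

In the second case, \ref{B4} gives $\Omega(\theta^ad^{e_0}|V|)$ rainbow constellations in $F_1^*$. If $Y$ contains one of them, then $F_1$ does not extend. Indeed, a proper extension agrees with $F_1^*$ on the stars apart from their centres, and so it gives all the centres the same colour. The expected number of these constellations in $Y$ is $\mu=\Omega(\theta^{a+m_0}N)$. Embedding a constellation edge by edge, we see from \ref{B1} that any $t\ge1$ vertices lie in $O(\pH^{t-1}d^{e_0})$ constellations. So the sum over intersecting pairs in Janson's inequality is at most
\[
\mu\sum_{t=1}^{m_0}O(\pH^{t-1}d^{e_0}q^{m_0-t})=O(\mu),
\]
and $Y$ contains none of them with probability $\exp(-\Omega(\mu))$.
\end{proof}

Let $\beta$ be a branch over $Z$ and let $j$ be a colour. A colouring $\sigma$ of a superset of $Z$ belongs to $\Free(\beta,j)$ if the inner vertices of $\beta$ can be given colours so that:
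\begin{itemize}
\item the root does not get colour $j$;
\item each inner vertex of depth $1,\dots,k_1$ differs in colour from its parent; and
\item no child edge of a hub or a tip is monochromatic, where terminals are coloured by $\sigma$.
\end{itemize}
In this case no edge of $\beta$ is monochromatic. The condition depends only on the colours of the terminals. Put $x:=\log(4\Lambda^{-m})=O(\log(1/\theta))$, and call $\beta$ \emph{harmful} for $(\cC,j)$ if
\[
\Phi(\cC\cap\Free(\beta,j))<\Phi(\cC)-x.
\]

\begin{prop}\label{prop:harm}
Let $Z$ be typical and let $\cC$ be any set of colourings of a superset $W$ of $Z$. For every $y\in V$ and every colour $j$, the branches at $y$ over $Z$ that are harmful for $(\cC,j)$ have total weight at most $\theta$.
\end{prop}

\begin{proof}
We may assume that $g(\cC)>e^{-\Lambda N}$, as otherwise no branch is harmful. Condition $Y$ on the event that some member of $\cC$ extends to $W\cup Y$, and let $\sigma$ be such a member, chosen by a fixed rule. Then
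\begin{equation}\label{eq:sigma}
\Pr(\sigma\in\cC')\le g(\cC')/g(\cC)\qquad\text{for every }\cC'\subseteq\cC.
\end{equation}
Apply Lemma~\ref{lem:pin} to the weighted family of terminal sets of the branches, with $\tau=\Lambda$ and $\delta=\theta^2\Lambda^{2m}$. Its assumptions hold by Lemma~\ref{lem:weights}(c,d), as $c_1$ is small. We obtain a set $Q\subseteq Z$ with $O(\Lambda N)$ elements.

Given $\sigma_Q$, call a branch \emph{correlated} if the conditional law of the colours of its terminals is at total variation distance more than $\Lambda^m/2$ from the product of its marginals. By the inequalities of Pinsker and Markov, the expected weight of the correlated branches is $O(\delta/\Lambda^{2m})=O(\theta^2)$. Let $F$ be the partial colouring of $Z$, depending on $\sigma_Q$, with $F(z)=i$ whenever $\Pr(\sigma_z=i\mid\sigma_Q)\ge1-\Lambda$.

We claim that, if $\beta$ is neither correlated nor dead for $F$, then
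\begin{equation}\label{eq:free}
\Pr(\sigma\in\Free(\beta,j)\mid\sigma_Q)\ge\Lambda^m/2.
\end{equation}
Colour the inner vertices of depth less than $k_1$ greedily from the root. Consider a hub whose parent has colour $j'$. Since its child edges contain no $j'$-rainbow star, there is a colour $i\ne j'$ such that each child edge has a tip that is not forced to $i$. Give the hub colour $i$. As no tip is stuck, we can give every tip a colour in which it is not blocked, avoiding $i$ at one tip in each child edge. Now each child edge of a tip of colour $i'$ has a terminal $z$ with $\Pr(\sigma_z\ne i'\mid\sigma_Q)>\Lambda$. These terminals are distinct, so under the product of the marginals all of them avoid the relevant colours with probability at least $\Lambda^m$. This proves~\eqref{eq:free}.

By~\eqref{eq:sigma}, a harmful branch satisfies $\Pr(\sigma\in\Free(\beta,j))<\Lambda^m/4$. By~\eqref{eq:free}, it is therefore correlated or dead with probability at least $1/2$. Let $\mathcal E$ be the event that the dead branches have weight at least $\theta/4$. Then the weight of the harmful branches is at most
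\[
O(\theta^2)+\theta/2+2M_0\Pr(\mathcal E).
\]
It remains to bound $\Pr(\mathcal E)$. Given $\sigma_Q$, with probability at least $1/2$ the colouring $\sigma$ disagrees with $F$ at no more than $2\Lambda|Z|$ vertices. If this happens and $\mathcal E$ holds, then $\sigma$ extends a partial colouring $F_1$ as in Lemma~\ref{lem:kill}. This $F_1$ is determined by $\sigma_Q$ and the set of disagreements, so there are $\exp(O(\Lambda\log(1/\Lambda)N))$ possibilities for it. By~\eqref{eq:sigma} and Lemma~\ref{lem:kill},
\[
\Pr(\mathcal E)\le2\exp\big(O(\theta^\alpha\log(1/\theta)N)-\Omega(\theta^{\alpha-1}N)\big)\le2e^{-\Lambda N}\le\theta^2.\qedhere
\]
\end{proof}

\section{The cost of a single vertex}\label{sec:vertex}

Fix an integer $b\ge\max\{16\alpha+28,16/c_1\}$ and let $b_1$ be given by Lemma~\ref{lem:core}. Call a set \emph{good} if it is typical and has the property in that lemma. Subsets of good sets are good, and $V_p$ is good with probability at least $1-2|V|^{-3}$. In this section we prove the following.

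\begin{prop}\label{prop:entropy}
Let $\psi(t):=t^{-1}\log\Ex e^{t\Phi(V_p)}$. For all $t>0$,
\[
\psi'(t)\le O(N/\theta)+\zeta/t^2,\qquad\text{where}\quad\zeta=O(N\theta^{b/4})+|V|^{-\Omega(1)}.
\]
\end{prop}

\subsection{Skeletons}
A \emph{fan} at a vertex $u$ of the current set is a path of fewer than $L$ clean steps from $u$, possibly empty, followed by $K$ clean steps whose parent is the last vertex of the path.

Given $v\in Z$, we grow a set inside $\cH[Z]$ as follows. First we build the ball of radius $b_1$ around $v$, one layer at a time and one edge at a time. In each layer, we begin with a maximal family of clean steps whose parents lie in the earlier layers, and then add the remaining edges that bring new vertices. By maximality, the latter steps are degenerate. Next we scan the vertices of the growing set in order of arrival. While at $u$, we keep adding fans at $u$ and loops with at most $sL+1$ steps, for as long as there are any. We abort as soon as the set has more than $\log^2|V|$ vertices. Let $U$ be the final set.

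\begin{lemma}\label{lem:mass}
We have $\sum_U(M_1p)^{|U|}=O(p)$, where $U$ ranges over all sets at which the process from $v$ can stop or abort.
\end{lemma}

\begin{proof}
Consider the scanning phase first. We claim that, from any state, the sum of $p^{\#\text{new vertices}}M_1^{|U|}$ over all continuations is at most $M_1^i(2M_1)^{j}$, where $i$ vertices have been fully scanned and $j$ have not. Use backward induction. Moving to the next vertex halves the bound. The sum of $(2M_1p)^{\#\text{new vertices}}$ over all fans at $u$ is at most $1/4$ by~\eqref{eq:K}, and the same sum over all loops is at most $1/4$ by~\eqref{eq:loops}. This proves the claim.

Now let $M$ be a constant and let $X$ be the union of the layers built so far. By~\eqref{eq:loops}, the sum of $(Mp)^{\#\text{new vertices}}$ over all possibilities for the next layer, complete or not, is at most $2\exp(DM^{s-1}|X|)$. So each layer replaces a bound of the form $M^{|X|}$ by one of the same form with a larger constant. There are only $b_1$ layers, and $v$ itself contributes a factor $p$.
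\end{proof}

Suppose that the process does not abort. Then there is no short loop at $U$. There is also no fan at any vertex of $U$, since such a fan would have been available when that vertex was scanned. By Lemma~\ref{lem:forest}, the neighbourhood of $U$ of depth $L$ is a forest. Each vertex of depth less than $L$ in this forest has fewer than $K$ child edges.

Let $y_1,\dots,y_B$ be the vertices of depth one, so that $B\le sK|U|$, and put $T:=U\cup\{y_1,\dots,y_B\}$. Following the steering rule down the forest from $y_i$ determines a tree $\beta_i$ with the shape of a branch. Let $S$ consist of $T$ and the inner vertices of all the $\beta_i$, and put $Z':=Z\setminus S$. The forest structure gives the following.
\begin{itemize}
\item Each $\beta_i$ is a branch at $y_i$ over $Z'$, and these branches are vertex-disjoint.
\item Every edge of $\cH[Z]$ that meets $S$ lies inside $T$ or belongs to some $\beta_i$.
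\item Each $y_i$ lies in exactly one edge inside $T$, and its parent is in $U$.
\end{itemize}
Also $|S|=O(|U|)$, and every $y_i$ is at distance more than $b_1$ from $v$. We call $(U,T,\beta_1,\dots,\beta_B)$ the \emph{skeleton} of $v$ in $Z$.

A \emph{frame} at $v$ is a pair $(U,T)$ that arises in this way from some good set and in which $U$ is colourable. The set $T$ is obtained from $U$ by adding child edges, so Lemma~\ref{lem:mass} and the definition of $M_1$ give
\begin{equation}\label{eq:frames}
\sum_{\text{frames at }v}p^{|T|}M_0^B2^{|U|}\le\sum_Up^{|U|}\big(2\exp(DM_0^{s-1})\big)^{|U|}=O(p).
\end{equation}

\subsection{Leaving a few branches in place}
Fix a frame $(U,T)$ at $v$, a good set $Z'$, and $J\subseteq[B]$ with $|J|<b$. Let $X:=\{v\}\cup\{y_i:i\in J\}$. Delete from $T$ all $y_i$ with $i\notin J$. Then repeatedly delete a vertex outside $X$ that lies in at most one of the edges spanned by the remaining vertices. Let $R$ be what is left, and let $I_J$ be the union of the components of $\cH[R]$ that meet $\{y_i:i\in J\}$. As $T$ is contained in a good set, $|I_J|\le b_1$. The vertices $y_i$ are far from $v$, and therefore
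\[
v\notin I_J .
\]

A \emph{partial choice} is a family $\kappa=(\beta_i)_{i\in J}$, where $|J|<b$ and each $\beta_i$ is a branch at $y_i$ over $Z'$. Let $W_\kappa$ consist of $Z'$, $I_J$, and the inner vertices of these branches. By the pigeonhole principle, we may fix a colouring $\chi$ of $I_J$ such that the set $\cC_\kappa$ of colourings of $W_\kappa$ that agree with $\chi$ satisfies
\begin{equation}\label{eq:chi}
\Phi(\cC_\kappa)\ge\Phi(W_\kappa)-b_1\log r .
\end{equation}
Extend $\chi$ to $U$ as follows. Colour $R\setminus I_J$ properly, which is possible because it is a subset of $U$. Then colour the deleted vertices of $U$ in reverse order of deletion, so that none of them completes a monochromatic edge. For $i\notin J$, let $j_i(\kappa)$ be the colour of the parent of $y_i$.

Let $h:=\lceil\theta^{-1/4}\rceil$. A full sequence $(\beta_1,\dots,\beta_B)$ of branches over $Z'$ is \emph{successful} if it contains a partial choice $\kappa=(\beta_i)_{i\in J}$ such that
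\begin{equation}\label{eq:success}
\Phi(\cC')\ge\Phi(\cC_\kappa)-Bhx,\qquad\text{where}\quad\cC':=\cC_\kappa\cap\bigcap_{i\notin J}\Free(\beta_i,j_i(\kappa)).
\end{equation}

\begin{lemma}\label{lem:repair}
Suppose that $Z$ is good, that $(U,T,\beta_1,\dots,\beta_B)$ is the skeleton of $v$ in $Z$, and that $U$ is colourable. If $(\beta_1,\dots,\beta_B)$ is successful, then $\Phi(Z\setminus\{v\})-\Phi(Z)=O(|U|\theta^{-1/2})$.
\end{lemma}

\begin{proof}
Take $\kappa$ and $\cC'$ as in~\eqref{eq:success}. Since $W_\kappa\subseteq Z\setminus\{v\}$, inequalities~\eqref{eq:chi} and~\eqref{eq:success} give
\[
\Phi(\cC')\ge\Phi(Z\setminus\{v\})-O(|U|\theta^{-1/2}).
\]
It thus suffices to show that $g(Z)\ge e^{-O(|S|)}g(\cC')$.

Every $\sigma\in\cC'$ extends to $Z$ so that no edge of $\cH[Z]$ meeting $Z\setminus W_\kappa$ is monochromatic. To see this, colour $U$ by the extension of $\chi$, and colour each $\beta_i$ with $i\notin J$ as in the definition of $\Free$. The edge that joins such a $y_i$ to its parent then gets two colours. Every other edge inside $T$ either lies in $I_J$ or was dealt with when we extended $\chi$.

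Let $\mathcal A$ be the event that every edge of $\cH[Z\cup Y]$ meeting $S$ lies in $Z$. By \ref{T1}, there are $O(|S|p^{-j})$ edges that meet $S$ and have exactly $j\ge1$ vertices outside $Z$. Harris's inequality therefore gives $\Pr(\mathcal A)\ge e^{-O(|S|)}$.

Suppose that $\mathcal A$ holds and that some $\sigma\in\cC'$ extends to a proper colouring of $W_\kappa\cup Y$. Colouring, or recolouring, $Z\setminus W_\kappa$ as above yields a proper colouring of $Z\cup Y$. Both events are decreasing in $Y$, so a second application of Harris's inequality completes the proof.
\end{proof}

\begin{lemma}\label{lem:pool}
For every frame and every good set $Z'$, the sum of the products of the weights of $\beta_1,\dots,\beta_B$, over all unsuccessful sequences, is $O(M_0^BB^{3b}\theta^{b/4})$.
\end{lemma}

\begin{proof}
We may assume that $B\ge1$. Let $\mu_i$ be the probability measure that gives each branch at $y_i$ its weight divided by $M_0$, and gives the remaining mass to a blank symbol that imposes no condition. Sample $\beta_i\sim\mu_i$ independently, in two stages. First draw a pool of $h$ independent samples from each $\mu_i$. Then pick one member of each pool uniformly at random.

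Consider a partial choice $\kappa$ made of pool members, with index set $J$. Starting with $\cC_\kappa$, go through all members $\beta$ of the pools with indices $i\notin J$, in a fixed order. If $\beta$ is harmful for the current set of colourings and the colour $j_i(\kappa)$, \emph{reject} it. Otherwise, intersect the current set with $\Free(\beta,j_i(\kappa))$. In total, $\Phi$ decreases by at most $Bhx$.

By Proposition~\ref{prop:harm}, each member is rejected with conditional probability at most $\theta$. There are at most $(Bh)^b$ choices of $\kappa$. So, except with probability
\[
(Bh)^b(Bh\theta)^{2b}=O(B^{3b}\theta^{5b/4}),
\]
every $\kappa$ rejects fewer than $2b$ members. Fix pools with this property.

Now start with $\kappa=\emptyset$. As long as $\kappa$ has fewer than $b$ members and rejects one of the picked branches, add that branch to $\kappa$. There are at most $(2b)^b$ possible runs of $b$ additions, and each requires $b$ specified picks. So we make $b$ additions with probability at most $(2b/h)^b=O(\theta^{b/4})$. Otherwise we end with a partial choice that rejects no picked branch. Then $\cC'$ contains the final set in the procedure for this $\kappa$, and~\eqref{eq:success} holds.
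\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
Let $Z=V_p$. We bound the right-hand side of~\eqref{eq:lsi}. Call $v\in Z$ \emph{exceptional} if one of the following holds:
\begin{itemize}
\item $Z$ is not good;
\item $Z$ contains a set at which the process from $v$ can abort;
\item $v$ lies in a minimal non-colourable subset of $Z$ with at most $\log^2|V|$ vertices.
\end{itemize}
For each $v$, this is an increasing event.

The expected number of exceptional vertices is $|V|^{-\Omega(1)}$. For the first two conditions, this follows from Lemmas~\ref{lem:core}, \ref{lem:typical}, and~\ref{lem:mass}, as $M_1\ge2$. For the third, note that a minimal non-colourable set is connected and has minimum degree at least two. If $Z$ is good, such a set therefore has at most $b_1$ vertices, and so it contains a member of the family from \ref{B3}, taken with $h=b_1$. By \ref{T1}, each member of this family inside $Z$ accounts for $(\log|V|)^{O(1)}$ vertices $v$.

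The function $e^{t\Phi(Z\setminus\{v\})}$ is decreasing and its mean is at most $2\Ex e^{t\Phi(Z)}$. By Harris's inequality, exceptional vertices contribute at most $|V|^{-\Omega(1)}\Ex e^{t\Phi(Z)}$ to~\eqref{eq:lsi}.

Now suppose that $v$ is not exceptional and $D_v>0$. Then $v\in Z$ and $Z\setminus\{v\}$ is colourable. It follows that $U$ is colourable, since a minimal non-colourable subset of $U$ would contain $v$. So $(U,T)$ is a frame. By Lemma~\ref{lem:repair},
\[
e^{t\Phi(Z\setminus\{v\})}\min\{t^2D_v^2,1\}\le e^{t\Phi(Z')}\big(O(t^2|U|^2/\theta)+\mathbf 1[(\beta_1,\dots,\beta_B)\text{ is unsuccessful}]\big).
\]
The set $Z$ is determined by the good set $Z'$ and the skeleton. Since $p|S|=o(1)$, we have $\Pr(V_p=Z)\le2p^{|S|}\Pr(V_p=Z')$. Moreover, $p^{|S|}$ is $p^{|T|}$ times the product of the weights of the branches. Sum first over the branches, using Lemmas~\ref{lem:weights} and~\ref{lem:pool}, and then over $Z'$. This shows that the contribution of $v$ is at most
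\[
\Ex e^{t\Phi(Z)}\sum_{\text{frames at }v}p^{|T|}M_0^B\cdot O\big(t^2|U|^2/\theta+B^{3b}\theta^{b/4}\big).
\]
Both $|U|^2$ and $B^{3b}$ are $O(2^{|U|})$. By~\eqref{eq:frames}, the sum is $O(p(t^2/\theta+\theta^{b/4}))$. Summing over $v$ gives the proposition.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Write $\pi(p)$ for the probability that $V_p$ is colourable, and put $\lambda(\theta):=\theta^{2\alpha+3}$.

\begin{lemma}\label{lem:step}
There is a constant $c_2\in(0,c_1]$ such that the following holds. Suppose that $|V|^{-c_1}\le\theta\le c_2$ and $\pi(p+\theta\pH)\ge e^{-\lambda(\theta)N}$. Then $\pi(p)\ge e^{-\lambda(\theta^2)N}$. If also $\theta\le|V|^{-c_1/2}$, then $\pi(p)\ge1-|V|^{-\Omega(1)}$.
\end{lemma}

\begin{proof}
Let $\lambda=\lambda(\theta)=\theta^3\Lambda^2$ and $t_1=\theta^2\Lambda$. As $t_1\le1$, we have
\[
\Ex e^{t_1\Phi(V_p)}\ge\Ex g(V_p)\ge\pi(p+q)\ge e^{-\lambda N},
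\]
that is, $\psi(t_1)\ge-\theta\Lambda N$. Integrating the bound of Proposition~\ref{prop:entropy} gives $\psi(t)\ge-O(\theta\Lambda N)-\zeta/t$ for all $t\le t_1$.

Put $u=t\Lambda N$. We always have $\Phi\le0$, and $\Phi(V_p)=-\Lambda N$ when $V_p$ is not colourable. Hence, for all $0<u\le\theta^2\Lambda^2N$,
\begin{equation}\label{eq:final}
\pi(p)+(1-\pi(p))e^{-u}\ge\Ex e^{t\Phi(V_p)}\ge\exp(-O(\theta)u-\zeta).
\end{equation}

First take $u=\lambda^2N=\theta^{4\alpha+6}N$, which tends to infinity. Since $b/4\ge4\alpha+7$ and $c_2$ is small, the right-hand side of~\eqref{eq:final} is at least $e^{-u/2}$. Therefore $\pi(p)\ge e^{-u/2}-e^{-u}\ge e^{-u}$, which is the first assertion.

If $\theta\le|V|^{-c_1/2}$, then $\zeta=|V|^{-\Omega(1)}$, because $b\ge16/c_1$. Taking $u=1$ in~\eqref{eq:final} gives $1-\pi(p)=O(\theta+\zeta)$, which is the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
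Let $\theta_0=c_3\eps$, where $c_3=\min\{c_2,1/(2C_0)\}$, and let $\theta_{j+1}=\theta_j^2$. Choose $C$ so that $\eps^C\le\lambda(\theta_0)$ for all $\eps\le1/2$, and choose $c$ so small that $\theta_0\ge|V|^{-c_1}$. Let $J$ be the first index with $\theta_J\le|V|^{-c_1/2}$, and note that $\theta_J\ge|V|^{-c_1}$. Put
\[
p_j:=p+(\theta_j+\dots+\theta_J)\pH,
\]
so that $p_0\le(1+\eps)p$ and $p_{J+1}=p$. The hypothesis gives $\pi(p_0)\ge e^{-\lambda(\theta_0)N}$. By the first assertion of Lemma~\ref{lem:step} and induction, $\pi(p_j)\ge e^{-\lambda(\theta_j)N}$ for all $j\le J$. The second assertion now yields $\pi(p)\ge1-|V|^{-c}$, after decreasing $c$ if necessary.
\end{proof}

\section{Applications}\label{sec:applications}

By Corollary~\ref{cor:main} and monotonicity, it suffices to verify \ref{B1}--\ref{B4} and that $\hat p=\Theta(\pH)$.

\subsection{Graphs}
\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
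Let $\cH$ be the hypergraph of copies of $H$ on $V=E(K_n)$. Then $s=e_H$, $d=\Theta(n^{v_H-2})$, and $\pH=\Theta(n^{-1/m_2(H)})$. We have $\hat p=\Theta(\pH)$ by~\cite{RR}. Note that $H$ has minimum degree at least two.

For \ref{B1}, a subgraph $J\subseteq H$ with $t$ edges and no isolated vertices lies in $O(n^{v_H-v_J})$ copies of $H$. If $2\le t<s$, then $(t-1)/(v_J-2)<m_2(H)$, which gives the bound on $\Delta_t$. If $T\cup\{u\}$ and $T\cup\{u'\}$ are distinct copies of $H$, then both have the same vertex set as $T$. This set contains the at least three ends of $u$ and $u'$, so there are $O(n^{v_H-3})$ such $T$.

For \ref{B2}, we keep track of an active endpoint of the current edge $u_j$, chosen arbitrarily for $u_0$. In the next copy of $H$, select another edge at the active endpoint and make its other end active. If two such steps end at a given edge, then each of the two copies of $H$ contains an end of that edge in addition to the edge through which it was entered. So there are $O(n^{2(v_H-3)})=O(d^2/|V|)$ possibilities.

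For \ref{B3}, we use the result of~\cite[Section~7.1]{FKSS} that a graph all of whose subgraphs $J$ satisfy $e_J/v_J\le m_2(H)$ has a $2$-colouring without monochromatic copies of $H$. We may therefore take for $\mathcal F$ all graphs $J$ with at most $h$ edges and $e_J/v_J>m_2(H)$.

For \ref{B4}, take a partial colouring with at least $\varphi d^{r-1}|V|$ rainbow stars. In all but an $O(1/n)$-proportion of all stars, the copies of $H$ share only the ends of the centre. If such a star is rainbow, then removing its centre leaves an edge-coloured graph of one of boundedly many types. So some type $S$ has homomorphism density $\Omega(\varphi)$ in our colouring.

It is shown in~\cite[Section~7.1]{FKSS} that, when $H$ is bipartite or collapsible, each such $S$ admits a colour-preserving homomorphism from some rainbow constellation $G$. Here the centres of $G$ are left out, and its copies of $H$ share no more vertices than they must. Thus $G$ is a subgraph of the graph obtained from $S$ by replacing each vertex with $v_G$ clones. By Jensen's inequality, cloning one vertex in this way turns a homomorphism density $\rho$ into one that is at least $\rho^{v_G}$. Hence $G$ has density at least $\Omega(\varphi)^{v_G^{v_S}}$. Only an $O(1/n)$-proportion of all maps are not injective, and $n^{v_G}=\Theta(d^{(r-1)s+1}|V|)$. So \ref{B4} holds for large $a$.
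\end{proof}

\subsection{Schur's theorem}
\begin{proof}[Proof of Theorem~\ref{thm:Schur}]
Let $\cH$ be the hypergraph of Schur triples in $[n]$. Then $s=3$, $d=\Theta(n)$, $\Delta_1=O(n)$, and $\Delta_2\le2$. Two given integers are the sum and the difference of at most one pair. This gives \ref{B1}, and also \ref{B2} with $k=1$ and any steering rule. We have $\hat p=\Theta(n^{-1/2})$ by~\cite{GRR}, see also~\cite{FKSS}.

For \ref{B3}, we use~\cite[Section~7.4]{FKSS}, which applies to all hypergraphs with $\Delta_2=O(1)$. It shows that every set that is not $2$-choosable contains one of two kinds of configuration, called there a clot and a connected set with at least $s-1$ degenerate elements. The counts given there show that the expected number of such configurations of bounded size in $[n]_{\pH}$ is $O(n^{-1/2})$.

For \ref{B4}, we follow~\cite[Section~7.3]{FKSS}. Suppose that there are $\Omega(\varphi n^r)$ rainbow stars. Losing a constant factor, we may fix their missing colour and, for each of the $r-1$ edges, whether the centre is the sum or the difference of the other two elements. Such a star is determined by its centre $u$ and the vector $\mathbf x\in[n]^{r-1}$ of the smaller of these elements. So the stars form a bipartite graph of density $\Omega(\varphi)$ between $[n]$ and $[n]^{r-1}$.

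By convexity, this graph has $\varphi^{O(1)}n^{3(r-1)+2}$ walks of the form $\mathbf x',u,\mathbf x,w,\mathbf x''$. Let $\mathbf y$ and $\mathbf z$ be the vectors that complete the stars $(\mathbf x,u)$ and $(\mathbf x,w)$. Then $|y_j-z_j|=|u-w|$ for every $j$, so $\mathbf y$ and $\mathbf z$ form a rainbow star with centre $|u-w|$. Together with $(\mathbf x',u)$ and $(\mathbf x'',w)$, this gives a rainbow constellation, unless two of its elements coincide. That happens for only $O(n^{3(r-1)+1})$ walks, and each constellation arises from $O(1)$ walks. So \ref{B4} holds for large $a$.
\end{proof}

\end{document}
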